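# Minimal surfaces of every genus g ≥ 3 in three-manifolds of positive Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed Riemannian three-manifold with positive Ricci curvature contains an embedded orientable minimal surface of every genus $g\ge 3$, with area bounded independently of $g$. Unless the manifold is a lens space $L(p,1)$ with $p\ge3$, the genera that occur are exactly those not less than the Heegaard genus. Previously this was known only for the three-sphere.

## 1. Introduction

Lawson [L] proved that the round three-sphere contains closed embedded minimal surfaces of every genus. We study the same realization problem in an arbitrary closed connected three-manifold $(M,\mathbf g)$ of positive Ricci curvature. The general problem of prescribing the genus is raised in the introductions of [CLW1] and [Ch].

By Hamilton [H], $M$ is diffeomorphic to a spherical space form $S^3/\Gamma$. Its Heegaard genus $h$ is $0$ if $\Gamma$ is trivial, $1$ if $\Gamma$ is nontrivial and cyclic, and $2$ otherwise. In the last case $\Gamma$ is nonabelian. By Frankel [F], a closed embedded minimal surface is connected and its fundamental group maps onto $\Gamma$. An orientable one therefore has genus at least $h$.

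**Theorem 1.** *Let $(M,\mathbf g)$ be a closed connected three-manifold with positive Ricci curvature. There is a constant $C=C(M,\mathbf g)$ such that, for every $g\ge3$, $M$ contains a closed connected orientable embedded minimal surface of genus $g$ and area at most $C$.*

*The same holds for every $g\ge h$, except possibly when $g=2$ and $M\cong L(p,1)$ with $p\ge3$.*

**Previous results.** To my knowledge, the best earlier results are the following.

- For $M=S^3$, Theorem 1 is due to Chu [Ch], who also reports independent work of Ketover.
- For every $M$, the least genus $g=h$ is realized, by Ketover–Marques–Neves [KMN]. Li–Wang–Yao [LWY] give lower bounds on the number of minimal tori in lens spaces.
- Ketover [K] realized genus $2$ in the *round* $L(p,q)$ with $q\not\equiv\pm1$, and the genera $2^n+1$ in certain round lens spaces.
- Marques–Neves [MN] found infinitely many minimal surfaces, without control of the genus.
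- For *generic* metrics on any closed three-manifold, Chu–Stern [CSt] found minimal surfaces of bounded area along an unspecified sequence of genera tending to infinity.

**What is new.** The new content is the case $M\ne S^3$, $g>h$. It implies that *every* metric of positive Ricci curvature has embedded minimal surfaces of bounded area and unbounded genus. The case $g=2$ gives the existence part of Ketover's flipping conjecture [K, Conjecture 2] for lens spaces of positive Ricci curvature, without the assertion about the index.

We do not decide the excluded case. It may be a true exception: for large $p$, the round $L(p,1)$ has no genus two minimal surface of area less than $4\pi^2/p$ [K].

**Method.** We use the key idea of Chu–Li–Wang [CLW2], who counted genus two minimal surfaces in $S^3$. One desingularizes a surface along its double curves using trigonometric polynomials. One then uses the linking of loops on the two sides to show that the resulting family cannot lose genus everywhere. This idea also underlies [Ch].

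Here we twist the linking number by a character of $\Gamma$ and record the *short* loops that appear just before a surface degenerates. This reduces the problem to three parity arguments of Sperner type. They use, respectively, the rank of $\Gamma$, a Reidemeister torsion, and a count of ideal tetrahedra.

## 2. The min-max input

From now on $M=S^3/\Gamma$ with $\Gamma\ne1$. A tilde denotes the preimage in $S^3$, or a chosen lift in the case of a disc. Distances refer to the round metric. Area and minimality refer to $\mathbf g$.

We recall the terminology of [CLW1, Ch]. A *punctate surface* is a closed set $S\subset M$ of finite area that is smooth and embedded outside a finite set $P$ and, isolated points aside, is the common boundary of two complementary open regions. We write $M\setminus S=\Omega^+\sqcup\Omega^-$ and call $\Omega^\pm$ the *sides*. The genus of $S$ is the total genus of $S\setminus P$.

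A *Simon–Smith family* is a family $(S_x)$ of punctate surfaces over a finite complex such that:

- the area is continuous;
- the set $\{(x,m):m\in S_x\}$ is closed;
- as $x\to x_0$, $S_x\to S_{x_0}$ smoothly away from a finite set $P(x_0)$ of uniformly bounded cardinality.

Over a convex parameter space we name the sides continuously. Thus a compact subset of $\Omega^\pm_{x_0}$ lies in $\Omega_x^\pm$ for all $x$ near $x_0$.

A *pinch-off process* is an isotopy except at finitely many points of space-time. At such a point, either some components shrink to a point, or a double cone forms and afterwards persists or splits into two discs. A *deformation* of $(S_x)$ is a Simon–Smith family $H(t,x)$, $t\in[0,1]$, such that $H(0,x)=S_x$ and each $H(\cdot,x)$ is a pinch-off process.

**Theorem 2** ([CLW1, Theorem 1.4], restated as [CLW2, Theorem 2.3]). *For a generic metric of positive Ricci curvature the following holds for all $g\ge1$ and $A>0$. The set $\mathcal M$ of orientable embedded minimal surfaces of genus at most $g$ and area at most $A$ is finite. Let $(S_x)$ be a Simon–Smith family of genus at most $g$, area at most $A$ and positive min-max width, and let $\delta>0$. Then there is a deformation $H$ such that, for each $x$, one of the following holds:*

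- *$H(1,x)$ has genus $0$;*
- *some $H(t,x)$ has the same genus as some $\Sigma\in\mathcal M$, and is $\delta$-close to $\Sigma$ both as a varifold and as a mod 2 flat cycle.*

Fix a Morse function on $M$ whose level sets have genus at most $h$, and let $A_0$ bound their areas. These level sets form a family of positive width, which can be added to any family as a separate component. So the width hypothesis can be dropped when $g\ge h$ and $A\ge A_0$.

## 3. Linking numbers and short loops

Let $\rho:\Gamma\to U(1)$ be a character that is either trivial or injective. Let $S$ be a punctate surface. For complex 1-cycles $a$ in $\tilde\Omega^+$ and $b$ in $\tilde\Omega^-$, put
$$\langle a,b\rangle=\sum_{\gamma\in\Gamma}\rho(\gamma)\operatorname{lk}(a,\gamma b).$$
Let $E^\pm(S)$ be the quotient of $H_1(\tilde\Omega^\pm;\mathbb C)$ by the kernel of this bilinear pairing. These two spaces are dual. Let $r(S)$ be their dimension. An element $\gamma$ acts on $E^\pm(S)$ as the scalar $\rho(\gamma)^{\pm1}$.

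Cycles in the complement persist in a Simon–Smith family, so $r$ is lower semicontinuous.

**Lemma 3.** *If $\rho$ is trivial, $r(S)$ is the genus of $S$. In general, if $S$ has finite genus, then*
$$r(S)=\sum_W\big(\operatorname{genus}W-\iota(W)\big).\tag{1}$$
*Here $W$ runs over the components of $S\setminus P$, and $\iota(W)$ is $1$ if $\rho$ is nontrivial on $\pi_1W$ and $0$ otherwise. Moreover, $r$ does not increase along a pinch-off process.*

*Proof.* Suppose first that $S$ is smooth. By Mayer–Vietoris, $H_1(\tilde S)\cong H_1(\tilde\Omega^+)\oplus H_1(\tilde\Omega^-)$. By Alexander duality, linking pairs the two summands perfectly. Hence $E^\pm(S)$ is the $\rho^{\pm1}$-eigenspace of $H_1(\tilde\Omega^\pm;\mathbb C)$. Conjugate eigenspaces have equal dimension, so $2r(S)$ is the dimension of the $\rho$-eigenspace of $H_1(\tilde S;\mathbb C)$. An Euler characteristic count gives (1).

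In general, take small balls about $P$ with boundaries transverse to $S$. Replace the part of $S$ inside them by disjoint discs, obtaining a smooth surface $\hat S$. The homology of the lifted sides of $\hat S$ is generated by push-offs of curves outside the balls, so $r(\hat S)\le r(S)$. Conversely, any finite set of cycles in the complement of $\tilde S$ misses all sufficiently small balls. Thus $r(\hat S)\to r(S)$ as the balls shrink. This proves the first two assertions.

By (1), $r$ is unchanged by isotopy and by splitting a double cone. Along a pinch-off process it is therefore constant between singular times and right-continuous at them. Lower semicontinuity gives the last assertion. ∎

An *$\varepsilon$-short class* of $S$ is a **nonzero** element of $E^+(S)$ or $E^-(S)$ represented by a loop of diameter less than $\varepsilon$. Such a loop lies in a ball of radius $\varepsilon$, and this ball must meet $\tilde S$. Hence:

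> **(S)** An $\varepsilon$-short class pairs to zero with every cycle on the other side at distance more than $2\varepsilon$ from $\tilde S$.

**Lemma 4.** *Let $(S_y)$ be a Simon–Smith family of bounded genus, and fix $y_0$ and $\varepsilon>0$. If $y$ is close enough to $y_0$ and $r(S_y)>r(S_{y_0})$, then $S_y$ has an $\varepsilon$-short class.*

*Proof.* Let $B$ be a disjoint union of closed balls of diameter less than $\varepsilon$ about $P(y_0)$, with $\partial B$ transverse to $S_{y_0}$. For $y$ near $y_0$, the surfaces $S_y$ and $S_{y_0}$ are isotopic in $M\setminus\operatorname{int}B$. So the pairing of $S_y$, restricted to cycles outside $\operatorname{int}\tilde B$, has rank at most $r(S_{y_0})$.

Suppose that $S_y$ has no $\varepsilon$-short class. Then all cycles in $\tilde B$ have class zero. Represent a given class of $E^+(S_y)$ by a cycle $a$ with $\gamma a=\rho(\gamma)a$, so that $\langle a,b\rangle=|\Gamma|\operatorname{lk}(a,b)$.

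Let $R$ be a component of $\tilde\Omega^+_y\cap\partial\tilde B$. Push $\partial R$ along $\partial\tilde B$ into $\tilde\Omega_y^-$, obtaining a cycle $b$. Then $a\cdot R=\pm\operatorname{lk}(a,b)=0$. By Mayer–Vietoris, $a$ is homologous in $\tilde\Omega_y^+$ to the sum of a cycle in $\tilde B$ and a cycle outside $\operatorname{int}\tilde B$.

The same argument applies to $E^-$. All classes are thus represented outside $\operatorname{int}\tilde B$, so $r(S_y)\le r(S_{y_0})$. ∎

**Lemma 5.** *Suppose $N\varepsilon$ is less than the injectivity radius of $M$. Then any $N$ $\varepsilon$-short classes of $S$ can be multiplied by roots of unity so that all pairings between them are integers.*

*Proof.* Cover the projections of the loops by $N$ closed balls of radius $\varepsilon$. Whenever two balls meet, replace them by a ball that contains both and whose radius is the sum of their radii. This ends with disjoint embedded balls of radius at most $N\varepsilon$, each meeting $S$. Choose one lift of each ball, and move the loops into these lifts by deck transformations. Then only $\gamma=1$ contributes to the pairings. ∎

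Call a side *full* if the fundamental group of one of its components maps onto $\Gamma$. This is an open condition in a family.

**Lemma 6.** *At least one side of a punctate surface $S$ is full. If both are, then $\pi_1W\to\Gamma$ is onto for some component $W$ of $S\setminus P$, and $\operatorname{genus}W\ge h$.*

*Proof.* Since $S^3\setminus\tilde P$ is simply connected, the dual graph of $\tilde S\setminus\tilde P$ in it is a tree. The finite group $\Gamma$ acts on this tree preserving the sides, so it fixes a vertex. If it fixes vertices on both sides, it fixes an edge between them. This gives $W$.

Loops generating $\Gamma$ lie in a compact connected piece of $W$ whose boundary curves are contractible in $M$. So $\Gamma$ is a quotient of a closed orientable surface group of genus at most $\operatorname{genus}W$. ∎

Fix $g\ge h$. Put $r_0=g$ if $\rho$ is trivial and $r_0=g-1$ otherwise, and assume $r_0\ge1$. A *cell* is a Simon–Smith family of genus at most $g$ over a convex body $X$, with $r=r_0$ on $\operatorname{int}X$ and $r<r_0$ on $\partial X$. We will construct cells for which the following assumption is contradictory.

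> **(∗)** The metric is generic, $A\ge A_0$ bounds the areas in the cell, and there is no orientable embedded minimal surface of genus $g$ and area at most $A$.

**Proposition 7.** *Under (∗), a cell has a deformation $H$ with the following properties. Let $\mathcal O=\{(t,x):r(H(t,x))=r_0\}$.*

1. *Over $\mathcal O$, the paired spaces $E^\pm(H(t,x))$ are identified with fixed spaces $E^\pm$, in such a way that every fixed cycle has a locally constant class.*
2. *For every $\varepsilon>0$ there is a continuous $\theta:\operatorname{int}X\to[0,1]$, vanishing near $\partial X$ and with graph in $\mathcal O$, such that every $H(\theta(x),x)$ has an $\varepsilon$-short class.*

*Proof.* Take $H$ from Theorem 2, with $\delta$ small. We claim that $r(H(1,x))<r_0$ for all $x$. For trivial $\rho$ this follows from (∗) and Lemma 3.

Let $\rho$ be injective. By Frankel's theorem, each side of each $\Sigma\in\mathcal M$ contains an embedded loop generating $\Gamma$. Thicken these two loops to solid tori disjoint from $\Sigma$. If $S$ is $\delta$-close to $\Sigma$, then $S$ has small area in these solid tori, and its sides differ from those of $\Sigma$ by small volume. So some parallel copy of each loop lies in the corresponding side of $S$. By Lemma 6 and (1), $r(S)\le\operatorname{genus}S-1$. The claim now follows from (∗) and the monotonicity of $r$.

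By monotonicity, $r\le r_0$ everywhere and $\mathcal O$ deformation retracts to $\{0\}\times\operatorname{int}X$. Cycles giving bases at one point of $\mathcal O$ give bases at nearby points, since their pairing matrix does not change. So $E^\pm$ are local systems on the contractible open set $\mathcal O$. This proves 1.

By Lemma 4, the complement of $\mathcal O$ has an open neighbourhood $U$ such that all surfaces over $U\cap\mathcal O$ have an $\varepsilon$-short class. For $x\in\operatorname{int}X$, call $t$ admissible if $(t,x)\in\mathcal O$ and $[t,1]\times\{x\}\subset U$. The admissible $t$ form a nonempty interval, and each remains admissible for nearby $x$. Near $\partial X$, the value $t=0$ is admissible. A partition of unity gives $\theta$. ∎

**Markings.** Say that $v\in E^\pm$ is *short at $x$* if it is $\varepsilon$-short for $H(\theta(x),x)$. This is an open condition on $x$.

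Let $X'\subset\operatorname{int}X$ be a convex body. By the Lebesgue number lemma, every sufficiently fine triangulation of $X'$ has a *marking*: each vertex is assigned a class that is short on its whole closed star. If some class from a given finite list is short at each point of a compact set, then the vertices in that set can be marked from the list.

We always take $\varepsilon$ so small that Lemma 5 applies to the marks of any simplex.

## 4. The families

### Desingularization

Let $Q:M\to\mathbb R$ be smooth, and suppose that its critical points on $Q^{-1}(0)$ form a circle. Suppose that near this circle $Q=y_1y_2$, in coordinates
$$(y,u)\in(\mathbb D^2\times\mathbb R)\big/\,(y,u)\sim(\pm y,u+1),$$
for one choice of the sign. Fix a cutoff $\chi(|y|)\in[0,1]$, supported in this chart and equal to $1$ near the circle.

Let $n\ge1$ and $\Delta=\{x\in\mathbb R^{2n}:x_j\ge0,\ \sum x_j=1\}$. Put $u_0=0$, $u_j=x_1+\dots+x_j$ and $I_j=(u_{j-1},u_j)$. Following [CLW2, Ch], define
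$$f_x(u)=\prod_{j=1}^{2n}\sin\pi(u_j-u),\qquad Q_x=Q+\kappa\chi f_x,\qquad S_x=Q_x^{-1}(0),$$
with sides $\Omega_x^\pm=\{\pm Q_x>0\}$. Here $\kappa>0$ is small, depending on $n$. The function $f_x$ is positive on $I_j$ for odd $j$ and negative for even $j$. The singular points of $S_x$ are the points $(0,u)$ where $u$ is a multiple root of $f_x$.

If there are two critical circles, we do this at each, and $\Delta$ is a product of two simplices.

For $x\in\operatorname{int}\Delta$ the surface $S_x$ is smooth. Consider the discs
$$D_j=\{y=(s,(-1)^js),\ u\in\bar I_j,\ s^2\le\kappa|f_x(u)|\}.$$
Up to isotopy, $\Omega_x^+$ is obtained from $\{Q>0\}$ by attaching 1-handles whose cocores are the $D_j$ with $j$ odd. Likewise $\Omega_x^-$ is obtained from $\{Q<0\}$, using the $D_j$ with $j$ even.

Choose lifts $\tilde D_j$, and push $\partial\tilde D_j$ slightly outward in the plane of the disc. This gives classes
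$$e_j\in E^-\quad(j\text{ odd}),\qquad e_j\in E^+\quad(j\text{ even}).$$
Pairing with $e_j$ counts intersections with the translates of $\tilde D_j$, weighted by $\rho^{\pm1}$. The diameter of $D_j$ tends to $0$ uniformly as $x_j\to0$.

We will always be in one of two situations.

- **(T1)** The character $\rho$ is trivial and both sets $\{\pm Q>0\}$ are connected. Then the $e_j$ are linearly independent, because each disc is crossed once by a loop in its side that misses the other discs.
- **(T2)** Every component of $\{Q\ne0\}$ is a solid torus on which $\rho$ is nontrivial. Then the $e_j$ form bases of $E^\pm$. Indeed, the preimages of these solid tori have no homology in the $\rho^{\pm1}$-eigenspaces, so intersection numbers with the cocores are coordinates on $E^\pm$.

### Collapsing balls

Let $B\subset M$ be a smooth closed ball. Radial shrinking in a prescribed neighbourhood of $B$ gives a smooth family of maps $\Psi_s:M\to M$, $0\le s\le1$. Here $\Psi_0=\mathrm{id}$, and $\Psi_s$ is a diffeomorphism for $s<1$. The map $\Psi_1$ sends $B$ to a point and sends $M\setminus B$ diffeomorphically onto the complement of that point.

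We use families $(\Psi_\tau)_{\tau\in Y}$, where $Y$ is a point, the interval $[-1,1]$, or the unit disc. Along the radius ending at $\tau\in\partial Y$, the family is such a collapse of a ball $B_\tau$. When $Y$ is a point, $\Psi=\mathrm{id}$. The data $Q,\chi,\Psi$ will not depend on $g$. Let $L$ be a common Lipschitz constant of the $\Psi_\tau$ with respect to $\mathbf g$.

**Lemma 8.** *Assume that (T1) or (T2) holds and that $S_x$ is connected of genus $g$, with $r(S_x)=r_0$, for $x\in\operatorname{int}\Delta$. Assume also:*

> **(B)** *For all $x\in\operatorname{int}\Delta$ and $\tau\in\partial Y$, a lift of $B_\tau\setminus S_x$ contains a loop with nonzero class.*

*Then, for small $\kappa$, the surfaces $\Psi_\tau(S_x)$ form a cell over $X=\Delta\times Y$, with areas at most $L^2(\operatorname{area}Q^{-1}(0)+1)$.*

*Proof.* Where $\chi=1$, almost every line parallel to a $y$-axis meets $S_x$ at most once. Every line parallel to the $u$-axis meets it at most $2n$ times per period. So the coordinate area of $S_x$ in a box of size $d\times d\times l$, with $l\le1$, is at most $2dl+2nd^2$. Taking $l=1$, then $d$ small, then $\kappa$ small, gives the area bound.

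Taking $l=d$ shows that area does not concentrate at singular points. Hence $\operatorname{area}\Psi_\tau(S_x)=\int_{S_x}\operatorname{Jac}(\Psi_\tau|_{S_x})$ is continuous. Closedness is clear. Smooth convergence holds away from the collapsed point and the images of the singular points. So this is a Simon–Smith family, and its genus is at most $g$ by lower semicontinuity.

Every point of $\partial X$ is a limit of interior points having $\varepsilon$-short classes with $\varepsilon\to0$. Indeed, use $e_j$ if $x_j=0$, and use (B) if $x\in\operatorname{int}\Delta$. If $r$ were at least $r_0$ at that boundary point, then cycles at a fixed distance from the surface would span $E^\pm$ at these interior points. This contradicts (S). ∎

### Labels and degree

Given $\varepsilon$ and $\theta$, put $\Delta'=\{x\in\Delta:x_j\ge\eta\text{ for all }j\}$ and $X'=\Delta'\times(1-\eta)Y$. For small $\eta$, we have $\theta=0$ on $\partial X'$, and $e_j$ is short wherever $x_j=\eta$.

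The *label* of a nonzero $v\in E^-$ is the least odd $j$ such that $v\in\operatorname{span}(e_1,e_3,\dots,e_j)$. If there is none, the label is $2n-1$. Labels on $E^+$ are defined likewise with even indices. Thus $e_j$ has label $j$, and vectors with distinct labels are linearly independent.

Let $c$ be the barycentre and $v_j$ the vertices of the simplex $\Delta$. Then
$$(c-v_j)\cdot(x-c)=\tfrac1{2n}-x_j,\tag{2}$$
which is positive near the face $x_j=\eta$. We use this together with the following form of Sperner's lemma.

> **(D)** Let $f$ be a map on the boundary of a convex neighbourhood of $0$, with $f(\xi)\cdot\xi>0$ for all $\xi$. Then $f$ has degree one about $0$. If $f$ is a simplicial map to the boundary of a simplicial polytope with $0$ in its interior, then each facet is the image of an odd number of top simplices.

## 5. Noncyclic groups and $\mathbb{RP}^3$

Take $\rho$ trivial and $Y$ a point.

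If $\Gamma$ is not cyclic, then $M$ is Seifert fibred over a sphere with three cone points, one of which has order $2$ (see [S]). Near that fibre, $M$ is $(\mathbb D^2\times\mathbb R)/(y,u)\sim(-y,u+1)$, and $(y_1+iy_2)^2$ is a coordinate on the base.

Choose a smooth simple closed curve in the base that agrees with the real axis near this cone point and separates the other two cone points. Let $Q$ be the pullback of a defining function of the curve, chosen so that $Q=y_1y_2$ near the fibre and $Q$ is locally constant near the other exceptional fibres. The sets $\{\pm Q>0\}$ are solid tori, so $S_x$ has genus $n+1$.

For $\mathbb{RP}^3=S^3/\{\pm1\}$, let $Q$ be the product of the first two coordinates of $\mathbb R^4$. The sets $\{\pm Q>0\}$ are open balls, so $S_x$ has genus $n$.

In both cases (T1) holds, neither set $\{\pm Q>0\}$ is $\pi_1$-surjective, and $g=n+h-1$. Every $g\ge h$ arises.

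**Proposition 9.** *For this cell, (∗) is impossible.*

*Proof.* Take $H$ from Proposition 7. By Lemma 6, the set where $\Omega^+$ is not full and the set where $\Omega^-$ is not full are disjoint closed subsets of $[0,1]\times\Delta$. Choose a continuous function $\beta$ equal to $1$ on the first and $-1$ on the second.

If all odd $x_j$ vanish, then $f_x\le0$ and $\Omega_x^+\subset\{Q>0\}$, so $\beta(0,x)=1$. Similarly, $\beta(0,x)=-1$ if all even $x_j$ vanish.

On the compact set $\beta^{-1}(0)$ both sides are full, so $r\ge h$. Hence there is $\varepsilon>0$ such that each surface over this set has $h$ cycles on each side, at distance more than $2\varepsilon$ from it, with nonsingular pairing matrix. Use this $\varepsilon$ to define $\theta$. By (S):
$$\text{if }\beta(\theta(x),x)=0,\text{ the classes short at }x\text{ span at most }g-h=n-1\text{ dimensions of each }E^\pm.\tag{3}$$

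Mark a fine triangulation of $\Delta'$, giving each boundary vertex a class $e_j$ with $x_j=\eta$. Let $\lambda=(\lambda_1,\dots,\lambda_{2n}):\Delta'\to\Delta$ be the simplicial map sending a vertex with label $j$ to $v_j$. Put $\ell=(\lambda_j-\lambda_{j+2})_{1\le j\le2n-2}$, and define maps to $\mathbb R^{2n-1}$ by
$$f_0=(\lambda_1-\lambda_2,\ \ell),\qquad f_1=(\beta(\theta(x),x),\ \ell).$$
The map $f_0$ is a linear isomorphism applied to $c-\lambda$. By (2) and (D), it has degree $\pm1$ on $\partial\Delta'$.

Suppose $\ell=0$ at a point $x\in\partial\Delta'$. Since $\lambda(x)\in\partial\Delta$, either all odd $\lambda_j$ are positive and all even ones vanish, or the reverse. In the first case all odd $x_j$ are less than $2\eta$, so $\beta(0,x)>0$ if $\eta$ is small. In the second case $\beta(0,x)<0$. So the linear homotopy from $f_0$ to $f_1$ has no zero on $\partial\Delta'$.

Therefore $f_1$ vanishes at some $x\in\Delta'$. At this point all odd $\lambda_j$ or all even $\lambda_j$ are positive. So $n$ independent classes on one side are short at $x$, contradicting (3). ∎

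## 6. Lens spaces $L(p,q)$ with $q\not\equiv\pm1$

Here the surface consists of two Heegaard tori joined by $n$ necks. For $n=1$ this is a version of Ketover's flipping family [K].

Let $T=\mathbb R^2/\mathbb Z^2$ have coordinates $(u,v)$. Write $M$ as a union of solid tori $V_\pm$ with $V_+\cap V_-=T\times[-2,2]$ and $\partial V_\pm=T\times\{\mp2\}$. Call the last coordinate $w$. After replacing $q$ by $\pm q^{\pm1}$ modulo $p$ if necessary, the meridians of $V_+$ and $V_-$ are the level curves of $qu+pv$ and of $u$, where $1<q<p-1$.

Put $Q=w^2-\sin^2\pi v$ on $T\times[-2,2]$, and extend it positively. Near the circle $v=w=0$ we have $Q=y_1y_2$ with $y_{1,2}=w\pm\sin\pi v$. Take $\chi$ with small support.

Choose a degree one circle map $k(v)$ that vanishes on the range of $v$ over $\operatorname{supp}\chi$. Extend
$$\phi_+=qu+p\,k(v),\qquad\phi_-=u$$
to fibrations $V_\pm\to\mathbb R/\mathbb Z$ by discs. Let $\zeta=e^{2\pi i/p}$, $\zeta_+=\zeta$ and $\zeta_-=\zeta^q$. Let $\rho$ be the character that equals $\zeta_\pm^{\deg\phi_\pm}$ on loops in $V_\pm$.

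The set $\{Q\neq0\}$ consists of three solid tori, and $\rho$ takes the values $\zeta,\zeta^q,\zeta^q$ on their cores. So (T2) holds, $g=n+1$ and $r_0=n$. Every $g\ge2$ arises. Determinants in $E^-$ will refer to the basis $e_1,e_3,\dots,e_{2n-1}$.

### The negative side

The side $\Omega_x^-$ deformation retracts to the surface $T_0$ obtained from $T\times\{0\}$ by removing the $n$ odd discs. Let $\mu\subset T_0$ be any simple closed curve isotopic in $T$ to the meridian of $V_+$. Then $\pi_1T_0$ has generators $\nu,\mu,\alpha_1,\dots,\alpha_n$ and one relation $[\nu,\mu]=\alpha_1\cdots\alpha_n$. The $\alpha_i$ go around the holes. The map $\phi_+$ has degree $1$ on $\nu$ and degree $0$ on the other generators.

Let $\hat T_0$ be the infinite cyclic cover defined by $\phi_+$, and let $\Lambda=\mathbb Z[Z^{\pm1}]$. Then $H_1(\hat T_0;\mathbb Z)$ is a free $\Lambda$-module with basis
$$\mathcal B=(\mu,\alpha_1,\dots,\alpha_{n-1}),\qquad\text{and}\qquad (Z-1)\mu=\alpha_1+\dots+\alpha_n.$$
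Under the natural map to $E^-$, the variable $Z$ becomes $\zeta_+^{\pm1}$, and the $\alpha_i$ become the odd $e_j$ up to roots of unity. So the image of $\mathcal B$ satisfies
$$|\det\mathcal B|=|1-\zeta_+|^{-1}.\tag{4}$$
In particular $\mu$ has nonzero class. The same statements hold for $V_-$, with $\zeta_-$.

### The balls

Let $B_\pm\subset\operatorname{int}V_\pm$ be a ball containing $\{|\phi_\pm|\le\frac14\}\cap(T\times[-\frac32,\frac32])$. Take $Y=[-1,1]$. For $\pm\tau\ge0$, let $\Psi_\tau$ be the collapse of $B_\pm$, compactly supported in $\operatorname{int}V_\pm$.

We verify (B) for $B_+$. Choose a small $s<0$ with $s/q>-x_{2n}$, such that none of the numbers $s_i=(s+i)/q$, $0\le i<q$, is a root of $f_x$. Note that $f_x(s_0)<0$. On the support of $\chi$, the curve $\mu=\{\phi_+=s,\ w=0\}$ consists of segments $u=s_i$. If all $f_x(s_i)$ are negative, then $\mu\subset T_0$, and $\mu$ is the required loop.

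Otherwise $f_x(s_i)>0$ for some $0<i<q$. Choose a small $u_*\in I_1$, and a path $\sigma$ from $(u_*,0)$ to $(s_i,0)$ in the annulus $\{|\phi_+|<\frac14\}\subset T$. The loop $a=\partial(\sigma\times[-\frac32,\frac32])$ lies in $\Omega_x^+\cap B_+$. It meets the odd discs only at the two endpoints of $\sigma$, with opposite signs.

- If $s_i\notin I_1$, then $|\langle a,e_1\rangle|=1$.
- If $s_i\in I_1$, closing up $\sigma$ within $I_1$ gives a loop of $\phi_+$-degree $-i$. Hence $|\langle a,e_1\rangle|=|1-\zeta^i|\ne0$.

For $B_-$ the same argument applies with $q$ replaced by $1$, and then $\mu$ always lies in $T_0$. So Lemma 8 gives a cell.

**Proposition 10.** *For this cell, (∗) is impossible.*

*Proof.* Mark a fine triangulation of the $2n$-dimensional prism $X'$. Give each vertex over $\partial\Delta'$ a class $e_j$ with $x_j=\eta$. Call a $(2n-1)$-simplex a *door* if it carries all $2n$ labels.

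There is no door over $\partial\Delta'$, since the $x_j$ cannot all be small. By (2) and (D), each end of the prism contains an odd number of doors. Each $2n$-simplex has zero or two doors. So there is a sequence of doors from one end to the other in which consecutive doors lie in a common simplex.

The marks of a door are bases $a_1,\dots,a_n$ of $E^+$ and $b_1,\dots,b_n$ of $E^-$. Assign to the door the invariant
$$|\det(b_1,\dots,b_n)|\in\mathbb R_{>0}/\mathbb Q_{>0}.$$
Consecutive doors have the same $b_j$ or the same $a_i$. By Lemma 5, $|\det\langle a_i,b_j\rangle|$ is a positive integer for every door. So consecutive doors have the same invariant.

Now consider a door in the end $\tau=1-\eta$. There $\theta=0$, and the surface lies in a fixed compact subset of $\operatorname{int}V_+$. For small $\varepsilon$, the disjoint balls in the proof of Lemma 5 therefore lie in $V_+$. Lift each ball, with the loops it contains, to the infinite cyclic cover $\mathbb D^2\times\mathbb R$ of $V_+$. In that cover define
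$$\langle a,b\rangle_\Lambda=\sum_{m\in\mathbb Z}Z^{-m}\operatorname{lk}(a,Z^mb),$$
which is $\Lambda$-linear in $b$. For our loops only $m=0$ contributes. So $(\langle a_i,b_j\rangle_\Lambda)$ is the integer matrix of Lemma 5, and its determinant is a nonzero integer.

The isotopy $\Psi_\tau$ is supported in $V_+$, so we can express the lifted $b_j$ in the basis $\mathcal B$. The determinant of the coefficient matrix divides that integer in $\Lambda$. It is therefore a nonzero integer times a power of $Z$. By (4), the invariant of the door is $|1-\zeta|^{-1}$.

Likewise, doors in the other end have invariant $|1-\zeta^q|^{-1}$. So the absolute value of $\xi=(1-\zeta^q)/(1-\zeta)$ is rational. But $\xi$ is a unit of $\mathbb Z[\zeta]$, so the positive rational number $\xi\bar\xi$ equals $1$. This forces $q\equiv\pm1\pmod p$, a contradiction. ∎

## 7. Lens spaces $L(p,1)$ with $p\ge3$

The torsion argument gives nothing here. We instead desingularize two orthogonal Clifford tori, a configuration used for the round sphere by Choe–Soret [CSo]. The obstruction was suggested by the appearance of the dilogarithm in the higher torsion of circle bundles [IK], but the proof is elementary.

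### The cell

Let $\zeta=e^{2\pi i/p}$ act on $S^3\subset\mathbb C^2$ by scalar multiplication, and let $\rho(\zeta)=\zeta$. For $(z,w)\in S^3$ put $y_1+iy_2=w\bar z$ and $Q=y_1y_2$.

The function $Q$ descends under the Hopf map to $S^2$. There its zero set is two great circles, crossing at the north pole ($w=0$) and the south pole ($z=0$). Along these two fibres use the coordinates $u$ and $u'$ given by
$$z/|z|=e^{-2\pi iu/p},\qquad w/|w|=e^{2\pi iu'/p}.$$
They are defined modulo $p$ on $S^3$ and modulo $1$ on $M$.

Desingularize with $2n$ roots in the north and with two roots $0,x'$ in the south, where $x'\in[0,1]$. Primes will denote southern objects. The set $\{Q\neq0\}$ consists of four solid tori whose cores are Hopf fibres. So (T2) holds, $g=n+2$ and $r_0=n+1$. Every $g\ge3$ arises.

Choose the lift $\tilde D_1$ over $u\in[0,x_1]$, the lift $\tilde D_{2n}$ over $u\in[-x_{2n},0]$, and the lifts $\tilde D_1',\tilde D_2'$ over $u'\in[0,1]$.

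Let $O\subset S^2$ be a small open disc centred on the equator. Choose a smooth section $\sigma:S^2\setminus O\to S^3$ with $z>0$ over a northern cap and $w>0$ over a southern cap. Take the cutoffs to be supported over these caps. Let $B\subset M$ be a ball containing the image of
$$\{e^{i\psi}\sigma(\xi):\xi\in S^2\setminus O,\ |\psi|\le\pi/(2p)\}.$$

Rotate $O$, $\sigma$ and $B$ by $R_\varphi(z,w)=(z,e^{i\varphi}w)$, obtaining $O_\varphi$, $\sigma_\varphi$ and $B_\varphi$. The section $\sigma_\varphi$ has $u=0$ over the northern cap and $u'=p\varphi/2\pi$ over the southern cap. Let $Y$ be the unit disc, and put $\Psi_{se^{i\varphi}}=R_\varphi\Psi_sR_{-\varphi}$, where $\Psi_s$ collapses $B$.

For each $\varphi$ there are great circles $\ell^\pm$ through the poles that miss $O_\varphi$ and lie in $\{\pm Q>0\}$ away from the poles. Orient them to leave the north pole with $y_1>0$. Consider the loops $e^{i\psi}\sigma_\varphi|_{\ell^\pm}$, where $\psi$ is a small function that is constant on each cap. Let $m\in\mathbb Z/p$.

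- Suppose $u\in(0,x_1)$ and $u'\in(m,m+x')$ over the caps. Then the loop over $\ell^+$ lies in $\tilde\Omega^+$. It crosses $\tilde D_1$ and $\zeta^m\tilde D_1'$ once each, and no other lifted disc. Its class is
$$a_m=\mathbf a+\zeta^m\mathbf a'.$$
Here $\mathbf a,\mathbf a'\in E^+$ are, up to fixed signs, the dual basis vectors of $e_1,e_1'$.
- Suppose $u\in(-x_{2n},0)$ and $u'\in(m+x',m+1)$ over the caps. Then the loop over $\ell^-$ lies in $\tilde\Omega^-$. It crosses only $\tilde D_{2n}$ and $\zeta^m\tilde D_2'$, once each. Its class $b_m\neq0$ depends only on $m$.

If $p\varphi/2\pi\in[m,m+1]$, then a suitable small $\psi$ realizes one of these two cases. So a lift of $B_\varphi$ contains a loop of class $a_m$ or $b_m$. This verifies (B), and Lemma 8 gives a cell of dimension $2n+2$.

We also have
$$\langle a_m,b_m\rangle=0.\tag{5}$$
To see this, take $p\varphi/2\pi=m+x'$ and a small $\psi_0>0$. The choice $\psi\equiv-\psi_0$ gives $a_m$, and $\psi\equiv\psi_0$ gives $b_m$. The first loop bounds in the disc $e^{-i\psi_0}\sigma_\varphi(S^2\setminus O_\varphi)$, which misses every translate of the second loop.

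### From classes to points of the Riemann sphere

Let $F^\pm\subset E^\pm$ be spanned by those of $e_2,\dots,e_{2n-1}$ that lie in $E^\pm$. For $n=1$ both are zero. Among these vectors, the pairing of $e_i$ with $e_j$ is nonzero exactly when $|i-j|=1$. So the pairing matrix of $F^+$ and $F^-$ is triangular and nonsingular. Hence
$$E^+=F^+\oplus G,\qquad G=(F^-)^\perp=\operatorname{span}(\mathbf a,\mathbf a').$$

Identify $\mathbb P(G)$ with $\mathbb C\cup\{\infty\}$ by $[\mathbf a+\xi\mathbf a']\mapsto\xi$, and then stereographically with the unit sphere in $\mathbb R^3$. Each $v\in E^\pm\setminus F^\pm$ determines a point $\pi(v)\in\mathbb P(G)$:

- for $v\in E^+$, it is the line spanned by the $G$-component of $v$;
- for $v\in E^-$, it is the line $G\cap v^\perp$.

Northern and southern basis vectors pair to zero. Hence $\mathbf a$ lies in the span of the northern ones, and $\mathbf a'$ is a multiple of $e_2'$. Together with (5), this gives
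$$\pi(e_{2n})=\pi(e_1')=0,\qquad\pi(e_1)=\pi(e_2')=\infty,\qquad\pi(a_m)=\pi(b_m)=\zeta^m.\tag{6}$$

**Lemma 11.** *Suppose the marks of a simplex include bases of $F^+$ and $F^-$, and four classes outside $F^\pm$ whose points are not coplanar. Then at least three of these four lie in the same space $E^+$ or $E^-$.*

*Proof.* Otherwise two lie in each space. Their points are distinct, so together with the bases of $F^\pm$ they form bases of $E^\pm$. By Lemma 5 we may rescale these bases so that the pairing matrix is real. Then $F^\pm$, $G$ and the four points are all defined over $\mathbb R$. So the points lie on a real projective line in $\mathbb P(G)$. Such a line is a circle, so the points are coplanar. ∎

**Proposition 12.** *For this cell, (∗) is impossible.*

*Proof.* Mark a fine triangulation of $X'$. For small $\eta$, each boundary vertex can be marked in one of the following ways:

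- by $e_j$, at a vertex with $x_j=\eta$;
- by $e_1'$ or $e_2'$, at a vertex with $x'=\eta$ or $x'=1-\eta$ respectively;
- by $a_m$ or $b_m$, at a vertex with $\tau=(1-\eta)e^{i\varphi}$ and $p\varphi/2\pi\in[m,m+1]$.

Since $p\ge3$, the tetrahedra in $\mathbb R^3$ with vertices $0,\infty,\zeta^m,\zeta^{m+1}$ are nondegenerate and have disjoint interiors. Choose a point $o$ inside the one with $m=0$, outside the affine span of any three points $\pi(v)$ of marks.

Call a $(2n+1)$-simplex *special* if both of the following hold.

1. Exactly $2n-2$ of its marks lie in $F^\pm$, and they carry the labels $2,\dots,2n-1$.
2. At least three of its other four marks lie in $E^+$, and the convex hull of their four points contains $o$.

*The number of special simplices in $\partial X'$ is even.* It suffices to show that every $(2n+2)$-simplex with a special face has an even number of them. If the extra mark lies in $F^\pm$, then one label is repeated, and there are exactly two special faces.

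Otherwise there are five marks outside $F^\pm$. Their points define an affine map from a 4-simplex to $\mathbb R^3$, whose restriction to the boundary has degree zero. So an even number of the four-element subsets have convex hull containing $o$. By Lemma 11, each such subset has three marks in the same space. That space is $E^+$, because at least three of the five marks lie in $E^+$. So all these subsets give special faces.

*The number of special simplices in $\partial X'$ is odd.* Name each boundary vertex $e_j$, $e_j'$ or $m$, according to the way it was marked. A small simplex cannot carry all the names $e_j$, nor both $e_1'$ and $e_2'$. Its names $m$ lie in a pair of consecutive residues. So the names define a simplicial map
$$\partial X'\longrightarrow J=\partial\Delta^{2n-1}*\partial\Delta^1*C_p,$$
where $C_p$ is the boundary of a $p$-gon.

Centre the three factors of $X'$ at the origin. Place $e_j$ at $c-v_j$ in the first factor, $e_j'$ likewise in the second, and $m$ at $e^{2\pi i(m+1/2)/p}$ in the third. This realizes $J$ as the boundary of a simplicial polytope with $0$ in its interior. By (2) and the inequality $\pi/p<\pi/2$, our map satisfies the hypothesis of (D). So an odd number of boundary simplices map onto the facet
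$$\{e_2,\dots,e_{2n}\}\cup\{e_2'\}\cup\{0,1\}.\tag{7}$$

These are exactly the special boundary simplices. A simplex mapping onto (7) has points $0,\infty,1,\zeta$ by (6). Its marks $e_{2n}$ and $e_2'$ lie in $E^+$, so by Lemma 11 a third one does too.

Conversely, a special boundary simplex carries $e_2,\dots,e_{2n-1}$ and has four distinct points. By (6), it therefore carries two consecutive names $m,m+1$, together with either $\{e_{2n},e_2'\}$ or $\{e_1,e_1'\}$. The second pair lies in $E^-$ and is excluded by condition 2. The choice of $o$ forces $m=0$.

The two counts contradict each other. ∎

## 8. Proof of Theorem 1

For $M=S^3$ the theorem is proved in [Ch]. For lens spaces and $g=1$ it follows from [KMN]. Every other case of the statement is covered by one of the cells of Sections 5–7.

By Lemma 8, there is a constant $C$, independent of $g$, that exceeds both $A_0$ and all areas in these cells. Fix $g$, and choose generic metrics $\mathbf g_i\to\mathbf g$ of positive Ricci curvature. For large $i$ the same area bounds hold for $\mathbf g_i$. By Proposition 9, 10 or 12, assumption (∗) fails with $A=C$. So there is an orientable embedded $\mathbf g_i$-minimal surface $\Sigma_i$ of genus $g$ and area at most $C$.

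The lifts $\tilde\Sigma_i\subset S^3$ are connected and have fixed genus. We apply the Choi–Schoen compactness theorem [CSc], in its version for converging metrics of positive Ricci curvature (see [W]). A subsequence converges smoothly, with multiplicity one, to a $\Gamma$-invariant embedded minimal surface. Its quotient is a connected orientable embedded $\mathbf g$-minimal surface of genus $g$ and area at most $C$. ∎
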